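\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}

\title{Universally Defining Sets of Polynomials\\ in Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subset of $\zz[t_1,\dots,t_n]$ has a universal first-order definition in $\qq(t_1,\dots,t_n)$ if and only if its complement is listable. A single formula with one rational parameter defines all these sets, among them all finitely generated subrings. The same holds for a class of finite real extensions of the polynomial ring. Moreover, in every finitely generated transcendental extension of $\qq$ and for every $r\geq 2$, the sets definable by a $\Sigma_r$-formula are exactly the $\Sigma^0_r$-sets of the arithmetical hierarchy.
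\end{abstract}

\noindent 2020 Mathematics Subject Classification: Primary 12L99; Secondary 11U05, 11E81, 03D55.

\noindent Keywords and Phrases: Diophantine set, listable set, finitely generated field, Pfister form, Hilbert 10.

\section{Introduction}

Koenigsmann proved that $\zz$ is universally definable in $\qq$ \cite{Koe}. Daans extended this to all finitely generated domains whose fraction field is a global field \cite{Daa}. He asked whether the number of quantifiers can be bounded independently of the ring, and whether the theorem persists for finitely generated domains of higher dimension.

Over global fields one now knows which sets are universally definable. Following OpenAI's negative solution of Hilbert's tenth problem over $\qq$, it was shown that $\zz$ is diophantine in $\qq$; see Bhargava and Burungale \cite{BB} and the independent works cited there. Global function fields are treated in \cite{PV}, and number fields in \cite{NF}, where the general case relies on the announced proof of the $abc$ conjecture. Together with the theorem of Davis, Putnam, Robinson and Matiyasevich (DPRM), this identifies the universally definable sets with those whose complement is listable, that is, recursively enumerable.

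No such description is known for $\qq(t)$, where it is open whether $\zz[t]$ is diophantine. In this paper we obtain the description for all subsets of $\zz[t]$, and in any number of variables, without a diophantine definition of the polynomial ring. We first explain the argument for one variable.

\medskip

Let $A\subseteq\zz[t]$ have listable complement. By an inequality of Chebyshev, an integer polynomial of degree $e$ has absolute value at least $2^e$ somewhere on every interval of length $8$. For $a,M\in\qq$ one can therefore compute a finite set $\Phi(a,M)$ containing all integer polynomials which are bounded by $M$ on $[a-4,a+4]$. We claim that
\begin{equation}\label{eqintro}
\qq(t)\setminus A=\bigcup_{(a,M,Z)}\bigl\{f\in\qq(t)\bigm| |f|\leq M\text{ on }[a-4,a+4]\text{ and }f\notin Z\bigr\},
\end{equation}
where $(a,M,Z)$ runs over the triples in which $Z$ is a finite set containing $\Phi(a,M)\cap A$. Indeed, an element of $A$ which satisfies the bound lies in $Z$. Conversely, any $f\notin A$ is bounded on some interval of length $8$, and we can take $Z=\Phi(a,M)\setminus\{f\}$.

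The bound in \eqref{eqintro} can be expressed with sums of squares. The triples form a listable set, and we will see that listable conditions can be imposed existentially on a dense set of rational constants. The condition $f\notin Z$ needs more care, since $Z$ is given only by a code and its elements have unbounded degree. We certify it by showing that $f$ is $p$-adically close to a constant near one point, at which no element of $Z$ is close to that constant. Thus the right side of \eqref{eqintro} is diophantine. Nowhere do we have to certify that an element is a polynomial: the finiteness of $\Phi(a,M)$ is only ever applied to elements of $A$.

\medskip

Our first result is the following. Theorem~\ref{main} proves it also for certain finite extensions of the polynomial ring.

\begin{thm*}
Let $m,n\geq1$, $R=\zz[t_1,\dots,t_n]$ and $K=\qq(t_1,\dots,t_n)$. A subset $A$ of $R^m$ is universally definable in $K$ if and only if $R^m\setminus A$ is listable. There is one polynomial $P$ over $K$, depending only on $m$ and $n$, such that each such set has the form
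\[
A=\{f\in K^m\mid \forall y_1,\dots,y_N\in K: P(f,e,y_1,\dots,y_N)\neq0\}
\]
for some $e\in\qq$.
\end{thm*}

This applies to every decidable set of integer polynomials, such as the powers of $t_1$, the irreducible polynomials, or an ideal. It also applies to all finitely generated subrings of $R$, however singular, and so answers both of Daans' questions for these rings.

The first step of the argument uses orderings. The other two work in any finitely generated field of characteristic zero and positive transcendence degree. There they determine every level of the quantifier hierarchy beyond the first.

\begin{thm*}
Let $K$ be a finitely generated transcendental extension of $\qq$ and let $r\geq2$. A subset of $K^m$ is definable by a $\Sigma_r$-formula if and only if it is a $\Sigma^0_r$-set.
\end{thm*}

The closest earlier results are due to Daans and Dittmann, and to Dittmann and Pop. The former give universal definitions of rings of $S$-integers in function fields in one variable over global and certain other fields, for example of $\qq[t]$ in $\qq(t)$ \cite{DD}. The latter prove that the fields in our second theorem are bi-interpretable with arithmetic \cite{DP}. This describes their definable sets, but does not match the levels of the two hierarchies.

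Several of our tools come from earlier work. Denef used positivity to bound polynomials in his proof that listable sets are diophantine over the \emph{ring} $\zz[t]$ \cite{Den2}. He also introduced sums of squares and the additive reduction of an elliptic curve into the study of $\qq(t)$ \cite{Den1}. Dense diophantine sets of constants appear in \cite{Den1} and, in the $p$-adic setting, in the work of Kim and Roush \cite{KR}. We detect valuations by the isotropy of Pfister forms over quadratic extensions, as in \cite{DP} and \cite{BDD}. The results of \cite{BB,NF,PV} are not used.

Sections~\ref{sectforms} to~\ref{sectfinite} construct the diophantine sets which we need over a general field. The two theorems are proven in Sections~\ref{sectpoly} and~\ref{secthier}. We do not decide whether $\zz[t]$ is diophantine in $\qq(t)$, and we do not settle Daans' second question for all domains. For arbitrary rings of characteristic zero, Section~\ref{sectfingen} gives the following.

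\begin{cor*}
Let $K$ be a finitely generated transcendental extension of $\qq$. Every finitely generated subring of $K$, and more generally every listable subset of $K^m$, has both an $\exists\forall$-definition and an $\forall\exists$-definition in $K$.
\end{cor*}

\section{Logical preliminaries and notation}

Throughout, $K$ is a finitely generated extension of $\qq$ of transcendence degree $n\geq1$. Formulas are taken in the language of rings with constants for the elements of $K$. We call an existentially definable subset of $K^m$ \emph{diophantine}. A \emph{$\Sigma_r$-formula} is a prenex formula with $r$ alternating blocks of quantifiers, the first of which is existential. Since $K$ is not algebraically closed, every existential formula is equivalent over $K$ to one consisting of a single polynomial equation \cite[Proposition~2.1]{Daa}.

The field $K$ has a computable presentation, which is unique up to computable isomorphism because $K$ is finitely generated. So it makes sense to call a subset of $K^m$ listable, decidable or $\Sigma^0_r$. A set defined by a $\Sigma_r$-formula is $\Sigma^0_r$; in particular, diophantine sets are listable. Polynomials over $K$ can be factored effectively \cite[Section~19.2]{FJ}.

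Fix a transcendence basis $t=(t_1,\dots,t_n)$ and write $K=\qq(t,\theta)$ with $\theta$ integral over $\zz[t]$. Let $H(t,Y)\in\zz[t][Y]$ be the minimal polynomial of $\theta$, and let $d$ be its degree. By Hilbert's Irreducibility Theorem we may translate $t$ by a vector of integers and assume that
\[
H(0,Y)\text{ is irreducible over }\qq.
\]
If $K=\qq(t)$, we take $\theta=0$ and $H=Y$.

Let $a$ be an $n$-tuple from a field of characteristic zero. We say that $f\in K$ is \emph{defined at $a$} if $f=G(t,\theta)/h(t)$ for integer polynomials $G,h$ with $h(a)\neq0$. For a root $y$ of $H(a,Y)$ we then put $f(a,y)=G(a,y)/h(a)$. This evaluation is a homomorphism on the ring of elements defined at $a$.

Valuations may have arbitrary rank. The valuation ring of $w$ is denoted by $\Oo_w$ and its maximal ideal by $\mm_w$. We write $v_p$ for the $p$-adic valuation on $\qq_p$.

\section{Quadratic forms and valuations}\label{sectforms}

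Fix an odd prime $p$ and an integer $b$ which is a simple root of $H(0,Y)$ modulo $p$. Fix another odd prime $p'$ and an integer $c$ which is a non-square modulo both $p$ and $p'$. Let $\psi$ be the norm form of the quaternion algebra over $\qq$ ramified exactly at $p$ and $p'$. It becomes isotropic over $\qq(\sqrt c)$. For a tuple $u=(u_1,\dots,u_n)$ put
\[
q_u=\psi\otimes\langle1,u_1\rangle\otimes\dots\otimes\langle1,u_n\rangle .
\]
We use the following known form of Kato's local-global principle.

\begin{thm}[Jannsen, Kerz--Saito]\label{LGP}
Let $L$ be a finitely generated extension of $\qq$ of transcendence degree $n$ and let $u\in(L^\times)^n$. If $q_u$ is anisotropic over $L$, then it is anisotropic over the henselisation of $L$ at some valuation with finite residue field.
\end{thm}

\begin{proof}
We recall the deduction; compare \cite[Sections~2 and~3]{DP}. By the Milnor Conjecture \cite{OVV}, the class of the Pfister form $q_u$ in $H^{n+2}(L,\zz/2)$ is non-zero. Let $k$ be the algebraic closure of $\qq$ in $L$. By Jannsen's Hasse principle \cite{Jan}, the class stays non-zero over the function field $Lk_v$ for some place $v$ of $k$. Then $\psi$ is anisotropic over $k_v$, so $v$ lies above $p$ or $p'$.

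Consider a regular connected scheme of dimension $j\geq1$ which is projective and flat over a finite field of odd characteristic, or over the valuation ring of a non-dyadic local field. By \cite[Theorem~8.1]{KS}, a non-zero class in $H^{j+1}(-,\zz/2)$ of its function field has a non-zero residue at some point of codimension one. Gabber's alterations \cite{IT} provide such a model after a field extension of odd degree, and such an extension preserves non-vanishing. We can therefore take residues $n+1$ times, arriving at a non-zero class over a finite field. The resulting composite valuation, restricted to $L$, is as required.
\end{proof}

Let $\Delta$ be the set of valuations on $K$ whose residue field has characteristic $p$ or $p'$ and contains no square root of $c$.

Let $a\in(p\zz_{(p)})^n$. By Hensel's Lemma, $H(a,Y)$ has a unique root $\theta_a\in\zz_p$ congruent to $b$. This root is simple, so it extends to a root of $H(t,Y)$ in $\qq(\theta_a)[[t-a]]$. We obtain an embedding
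\[
K\longrightarrow\Omega_a=\qq_p((t_n-a_n))\cdots((t_1-a_1)).
\]
Let $w_a$ be the natural henselian valuation of rank $n+1$ on $\Omega_a$, with residue field $\mathbb F_p$. Its restriction to $K$ belongs to $\Delta$. The least positive value of $w_a$ is $w_a(p)$, and each $w_a(t_i-a_i)$ exceeds the value of every non-zero element of $\Omega_a$ which is algebraic over $\qq$. If $f\in K$ is defined at $a$ and $f(a,\theta_a)\neq0$, then
\begin{equation}\label{value}
w_a(f)=v_p(f(a,\theta_a))\cdot w_a(p).
\end{equation}

\begin{lem}\label{lemS}
There is a diophantine set $S\subseteq K\times K^n$ such that the following hold for all $x\in K$ and $a\in(p\zz_{(p)})^n$.
\begin{enumerate}[(a)]
\item If $(x,t-a)\in S$, then $w_a(x)\geq0$.
\item If $w(x)>0$ for all $w\in\Delta$, then $(x,t-a)\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S$ consist of the pairs $(x,u)$ for which there are vectors $y,z$ over $K$, orthogonal with respect to $q_u$ and not both zero, such that
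\[
q_u(y)+(c+x^2)\,q_u(z)=0.
\]
Put $u=t-a$. If $w_a(x)<0$, then $c+x^2=s^2$ for some $s\in\Omega_a^\times$. Vectors $y,z$ as above would give zeros $y\pm sz$ of $q_u$, not both trivial. But $q_u$ is anisotropic over $\Omega_a$ by Springer's Theorem. This proves (a).

For (b) it suffices to show that $q_u$ is isotropic over $L=K(\sqrt{c+x^2})$. Otherwise, by Theorem~\ref{LGP}, $\psi$ is anisotropic over the henselisation of $L$ at a valuation $w$ with finite residue field. The residue characteristic must then be $p$ or $p'$, and by Hensel's Lemma $c$ is not a square in the residue field. So $w|_K\in\Delta$ and $w(x)>0$. Now $c$ has the same residue as $c+x^2$, which is a square in $L$. This is a contradiction.
\end{proof}

From this we derive a test for integrality near a $p$-adic point.

\begin{prop}\label{propT}
There is a diophantine set $T\subseteq K\times K^n\times K$ such that the following hold for all $f\in K$ and $a\in(p\zz_{(p)})^n$.
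\begin{enumerate}[(a)]
\item If $(f,a,\varepsilon)\in T$ for some $\varepsilon\in K^\times$ algebraic over $\qq$, then $w_a(f)\geq0$.
\item If $f$ is defined at $a$ and $f(a,\theta_a)\in\zz_p$, then $(f,a,\varepsilon)\in T$ for all $\varepsilon\in\qq^\times$ with $v_p(\varepsilon)$ sufficiently large.
\end{enumerate}
\end{prop}

\begin{proof}
Define forms $N_1=Y_1$ and $N_{l+1}=N_l^2-cY_{l+1}^{2^l}$. For $w\in\Delta$ we have
\[
w(N_l(y_1,\dots,y_l))=2^{l-1}\min_i w(y_i).
\]
Let $(f,a,\varepsilon)\in T$ if either $f=0$, or $f\varepsilon\neq0$ and $(pp'/\nu,\,t-a)\in S$, where
\[
\nu=N_{n+3}\Bigl(\frac1f,\;p,\;\theta-b,\;\frac{t_1-a_1}{\varepsilon},\dots,\frac{t_n-a_n}{\varepsilon}\Bigr).
\]
Note that $\nu\neq0$. We may assume that $f\neq0$.

In the situation of (a), suppose that $w_a(f)<0$. Then all arguments of $N_{n+3}$ have positive value under $w_a$. Hence $w_a(\nu)\geq2w_a(p)$ and $w_a(pp'/\nu)<0$, contradicting Lemma~\ref{lemS}(a).

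For (b), write $f=G(t,\theta)/h(t)$ with $h(a)\neq0$. Take an integer $j>v_p(h(a))\geq0$ and assume that $v_p(\varepsilon)\geq j$. By Lemma~\ref{lemS}(b) it is enough to show that $w(\nu)\leq0$ for all $w\in\Delta$. So suppose that $w$ is positive on $p$, on $\theta-b$ and on every $(t_i-a_i)/\varepsilon$. We must show that $w(f)\geq0$.

Choose $b'\in\zz$ with $b'\equiv\theta_a\bmod p^j$. Modulo $p^j\Oo_w$ we have $t\equiv a$, and so $H(t,b')\equiv0$. Moreover $H(t,\theta)-H(t,b')=(\theta-b')\lambda$ for some $\lambda\in\Oo_w$ whose residue is that of $\frac{\partial H}{\partial Y}(0,b)$. Thus $\lambda$ is a unit, and $\theta\equiv b'$. It follows that $G(t,\theta)\equiv G(a,b')$ and $h(t)\equiv h(a)$ modulo $p^j\Oo_w$. From $f(a,\theta_a)\in\zz_p$ and the choice of $j$ we get $v_p(G(a,b'))\geq v_p(h(a))$. Therefore $w(G(t,\theta))\geq w(h(a))=w(h(t))$.
\end{proof}

\section{Listable sets of constants}\label{sectconst}

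We make two uses of the curves
\[
E_r: y^2=x^3+r(x-1),
\]
which have discriminant $-16r^2(4r+27)$ and $j$-invariant $6912r/(4r+27)$, and which contain the point $P_0=(1,1)$. Suppose that $r$ is a uniformiser of a discrete valuation of residue characteristic different from $2$ and $3$. Then $E_r$ reduces to $y^2=x^3$. The points with non-singular reduction form a subgroup, on which the residue of $x/y$ is a homomorphism to the additive group of the residue field \cite[III.2.5 and VII.2.1]{Sil}. It maps $P_0$ to $1$.

\begin{lem}\label{lemC}
There is a diophantine set $C\subseteq K^\times$ whose elements are algebraic over $\qq$ and such that $C\cap\qq$ is dense both in $\rr$ and in $\qq_p$.
\end{lem}

\begin{proof}
Let $k$ be the algebraic closure of $\qq$ in $K$. An elliptic curve $E$ over $\qq$ with $E(K)\neq E(k)$ is, over $\overline\qq$, a quotient of the Albanese variety of a smooth projective model of $K/k$. Such curves lie in finitely many isogeny classes over $\overline\qq$. Hence there is a prime $\ell>3$ at which all of them have potentially good reduction.

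Choose a prime $r>7$ with $\ell\mid4r+27$. The $j$-invariant of $E_r$ is not integral at $\ell$, so $E_r(K)=E_r(k)$. The reduction of $P_0$ modulo $r$ has order $r$, so $P_0$ has infinite order by Mazur's torsion theorem.

Put $z=x/y$. Let $C$ be the set of quotients $z(Q)/z(Q')$, where $Q,Q'$ are affine points of $E_r(K)$ with non-zero coordinates. In each of the compact groups $E_r(\rr)$ and $E_r(\qq_p)$ there is a sequence of non-zero multiples $Q$ of $P_0$ tending to the origin. As $z$ is a local parameter at the origin, $z(iQ)/z(jQ)$ tends to $i/j$ along this sequence, for all non-zero integers $i,j$. This proves the density.
\end{proof}

We fix such a set $C$ and put $C_0=C\cap\qq$.

\begin{prop}\label{const}
For every listable set $D\subseteq\qq^l$, the set $D\cap C_0^l$ is diophantine in $K$.
\end{prop}

\begin{proof}
Let $F=\qq(\theta_0)$. The embedding of $K$ into $\Omega_0$ takes values in $F((t_n))\cdots((t_1))$, and so gives a valuation $v$ on $K$ with residue field $F$. It is a coarsening of $w_0$. Let $B$ be the ring of elements of $K$ defined at $0$. As $H(0,Y)$ is irreducible, the residue map $B\to F$ is surjective with kernel $t_1B+\dots+t_nB$. The sets
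\[
V=\{f\in K\mid\exists\varepsilon,\eta\in C:(\eta f,0,\varepsilon)\in T\},\qquad I=t_1V+\dots+t_nV
\]
are diophantine. By Proposition~\ref{propT} and Lemma~\ref{lemC} they satisfy
\[
B\subseteq V\subseteq\Oo_v\qquad\text{and}\qquad B\cap\mm_v\subseteq I\subseteq\mm_v .
\]

Call a set $X\subseteq F^l$ \emph{liftable} if there is a diophantine set $\widetilde X\subseteq\Oo_v^l$ whose residues lie in $X$ and which contains every element of $B^l$ with residue in $X$. The zero set of a polynomial over $F$ is liftable: lift the polynomial to a polynomial $g$ over $B$, and take $\{x\in V^l\mid g(x)\in I\}$. Finite products and intersections of liftable sets are liftable. So are their coordinate projections, because $B\to F$ is surjective.

We claim that the ring of integers $\Oo_F$ is liftable. Consider the diophantine set
\[
J=\{0\}\cup\{x/y\mid(x,y)\in E_{t_1}(K),\ xy\neq0,\ \ x,x^{-1},y,y^{-1}\in V\}.
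\]
The points occurring here have non-singular reduction modulo $t_1$. The group $E_{t_1}(K)$ is finitely generated by the Lang--N\'eron Theorem \cite{LN}. Hence the residues of $J$ modulo $t_1$ generate a finitely generated additive group, and then so do its residues in $F$. Choose an integer $e\geq1$ which multiplies the latter into $\Oo_F$.

For a non-zero integer $j$, the point $jP_0$ has coordinates in $\qq(t_1)$ and reduces to $(j^{-2},j^{-3})$ at $t_1=0$. Its coordinates are therefore units of $B$. So every integer is the residue of an element of $J\cap B$. Let $\omega_1,\dots,\omega_d\in B$ lift a $\zz$-basis of $\Oo_F$. Then the set
\[
I+\sum_{i=1}^d\omega_i\bigl(eJ+\{0,\dots,e-1\}\bigr)
\]
shows that $\Oo_F$ is liftable.

By \cite{KP} or \cite{ABHS}, $\zz$ is diophantine over the ring $\Oo_F$. (If $K=\qq(t)$, then $\Oo_F=\zz$ and this is not needed.) So $\zz$ is liftable. By the DPRM theorem \cite{Mat}, so is every listable subset of $\zz^l$. Writing a rational tuple over a common denominator, we see that $D$ is liftable, say by $\widetilde D$. The residue map is injective on the elements of $K$ algebraic over $\qq$, and it is the identity on $\qq\subseteq B$. Hence $D\cap C_0^l=\widetilde D\cap C^l$.
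\end{proof}

In particular $C_0$ is diophantine, and thus an infinite listable set.

\section{Finite sets}\label{sectfinite}

Fix $m\geq1$ and a computable map $s\mapsto Z_s$ from $C_0$ onto the set of finite subsets of $K^m$, each given by a list of its elements.

\begin{prop}\label{finite}
The set $\{(s,f)\in C_0\times K^m\mid f\notin Z_s\}$ is diophantine.
\end{prop}

\begin{proof}
Let $D$ be the set of $(s,a,\beta,\eta)\in C_0\times C_0^n\times C_0^m\times C_0$ such that $a\in(p\zz_{(p)})^n$ and every $g\in Z_s$ has a coordinate $g_i$ which is defined at $a$ and satisfies
\[
v_p\bigl(g_i(a,\theta_a)-\beta_i\bigr)<v_p(\eta).
\]
Since $\theta_a$ can be computed to any $p$-adic precision, $D$ is listable. By Proposition~\ref{const} it is diophantine. We show that $f\notin Z_s$ if and only if
\begin{equation}\label{avoid}
\exists a,\beta,\eta\ \exists\varepsilon\in C_0:\quad(s,a,\beta,\eta)\in D\ \wedge\ \bigwedge_{i=1}^m\Bigl(\frac{f_i-\beta_i}{\eta},a,\varepsilon\Bigr)\in T .
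\end{equation}

If \eqref{avoid} holds, then $w_a(f_i-\beta_i)\geq w_a(\eta)$ for all $i$ by Proposition~\ref{propT}(a). By \eqref{value}, every $g\in Z_s$ violates one of these inequalities. So $f\notin Z_s$.

Conversely, let $f\notin Z_s$. The set $(C_0\cap p\zz_{(p)})^n$ is Zariski dense. So it contains a point $a$ at which the coordinates of $f$ and of all $g\in Z_s$ are defined, as are the inverses of all non-zero differences $f_i-g_i$. These differences then have non-zero values at $(a,\theta_a)$. Choose $\eta\in C_0$ with larger $p$-adic valuation than all these values, and then $\beta_i\in C_0$ with $v_p(f_i(a,\theta_a)-\beta_i)\geq v_p(\eta)$. Now $(s,a,\beta,\eta)\in D$, and Proposition~\ref{propT}(b) provides $\varepsilon$.
\end{proof}

\section{Sets of polynomials}\label{sectpoly}

Let $R$ be the integral closure of $\zz[t]$ in $K$. An element of $K$ lies in $R$ exactly when its characteristic polynomial over $\qq(t)$ has coefficients in $\zz[t]$, so $R$ is decidable. In this section we assume:
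\begin{equation}\label{real}
U=\{x\in\rr^n\mid\text{all roots of }H(x,Y)\text{ are real}\}\ \text{ contains arbitrarily large balls.}
\end{equation}
This holds for $K=\qq(t)$, where $R=\zz[t]$. It also holds for $\theta=\sqrt g$, whenever $g\in\zz[t]$ is a non-square whose leading form takes a positive value.

For $a\in\qq^n$ put
\[
\gamma_a=16n-\sum_{i=1}^n(t_i-a_i)^2\qquad\text{and}\qquad\mathbb B(a)=\{x\in\rr^n\mid\gamma_a(x)\geq0\}.
\]
The ball $\mathbb B(a)$ contains the cube $\prod_i[a_i-4,a_i+4]$. Let $\Sigma K^2$ be the set of sums of squares in $K$. Every element of $\Sigma K^2$ is a sum of $2^{n+2}$ squares; see \cite[Section~4]{CTJ}, where the Milnor Conjecture, since proven \cite{OVV}, is assumed. For rational $M\geq1$, membership in the set
\[
X(a,M)=\{f\in K^m\mid M^2-f_1^2-\dots-f_m^2\in\Sigma K^2+\gamma_a\Sigma K^2\}
\]
is therefore expressed by one existential formula in $f$, $a$ and $M$. We show that these sets cover $K^m$, and that each of them meets $R^m$ in a finite set as long as $\mathbb B(a)\subseteq U$.

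\begin{lem}\label{cover}
For every $f\in K^m$ there are $a\in C_0^n$ and $M\in C_0$ with $M\geq1$ such that $\mathbb B(a)\subseteq U$ and $f\in X(a,M)$.
\end{lem}

\begin{proof}
Write $f_i=G_i(t,\theta)/h(t)$. The real polynomials of degree at most $\deg h$ with maximum norm $1$ on the unit ball are uniformly Lipschitz there. So there is $\kappa>0$ such that each of them is free of zeros on some ball of radius $\kappa$ inside the unit ball. By rescaling, every ball of radius $\rho$ contains a ball of radius $\kappa\rho$ on which $h$ has no zero. By \eqref{real} and the density of $C_0$ in $\rr$, we find $a\in C_0^n$ such that $\mathbb B(a)\subseteq U$ and $h$ has no zero on $\mathbb B(a)$.

By compactness there is $M\in C_0$ with $M\geq1$ such that
\[
\gamma_a(x)\geq0\ \wedge\ H(x,y)=0\quad\Longrightarrow\quad\sum_iG_i(x,y)^2\leq M^2h(x)^2
\]
holds over $\rr$, and hence over every real closed field. So $M^2-\sum_if_i^2$ is non-negative for every ordering of $K$ for which $\gamma_a$ is positive. By Artin--Schreier theory it lies in $\Sigma K^2+\gamma_a\Sigma K^2$.
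\end{proof}

The next lemma rests on the classical discreteness of integer polynomials on long intervals.

\begin{lem}\label{northcott}
Given $a\in\qq^n$ with $\mathbb B(a)\subseteq U$ and a rational $M\geq1$, one can compute a finite set $\Phi(a,M)\subseteq R^m$ which contains $X(a,M)\cap R^m$.
\end{lem}

\begin{proof}
By Chebyshev's inequality, a real polynomial in one variable of degree $e$ with leading coefficient $\lambda$ has maximum norm at least $2^e|\lambda|$ on any interval of length $8$. It follows that a non-zero $g\in\zz[t]$ of degree $e$ in $t_i$ has maximum norm at least $2^e$ on $\prod_j[a_j-4,a_j+4]$. Indeed, by induction on $n$ we can fix the other variables so that the coefficient of $t_i^e$ has absolute value at least $1$.

A bound for $|g|$ on the cube thus bounds the degree of $g$ in each variable. By interpolation on a rational grid it also bounds the coefficients, and both bounds are computable. So we can compute a finite set $\Gamma\subseteq\zz[t]$ containing every $g$ with $|g|\leq(2M)^d$ on the cube.

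Now let $f\in X(a,M)\cap R^m$, and fix a representation of $M^2-\sum_if_i^2$ as an element of $\Sigma K^2+\gamma_a\Sigma K^2$. All elements which occur are defined at the points $x$ of a dense subset of the cube. For such $x$, the roots $y_1,\dots,y_d$ of $H(x,Y)$ are real, so evaluating the representation gives $|f_i(x,y_j)|\leq M$ for all $i,j$. The characteristic polynomial of $f_i$ over $\qq(t)$ has coefficients in $\zz[t]$, and specialises at $x$ to $\prod_j(Y-f_i(x,y_j))$. By continuity its coefficients are bounded by $(2M)^d$ on the whole cube, so they lie in $\Gamma$.

We may therefore take for $\Phi(a,M)$ the set of $m$-tuples of roots in $K$ of monic polynomials of degree $d$ with coefficients in $\Gamma$.
\end{proof}

\begin{thm}\label{main}
Assume \eqref{real}. There is a universal formula $\varphi(X_1,\dots,X_m,Y)$ such that, for every $A\subseteq R^m$, the following are equivalent.
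\begin{enumerate}[(i)]
\item $A$ is universally definable in $K$.
\item $R^m\setminus A$ is listable.
\item $A=\{f\in K^m\mid K\models\varphi(f,e)\}$ for some $e\in\qq$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (iii) implies (i). As $R$ is decidable, (i) implies (ii), and (ii) is equivalent to $K^m\setminus A$ being listable.

Let $(W_e)_{e\in C_0}$ be an effective enumeration of all listable subsets of $K^m$. Put
\[
D=\{(e,a,M,s)\in C_0^{n+3}\mid M\geq1,\ \mathbb B(a)\subseteq U,\ \Phi(a,M)\subseteq Z_s\cup W_e\}.
\]
The condition $\mathbb B(a)\subseteq U$ is decidable by Tarski's Theorem, so $D$ is listable. By Propositions~\ref{const} and~\ref{finite}, the condition
\begin{equation}\label{final}
\exists a,M,s:\quad(e,a,M,s)\in D\ \wedge\ f\in X(a,M)\ \wedge\ f\notin Z_s
\end{equation}
is given by an existential formula in $(f,e)$. Let $\varphi$ be its negation.

Assume (ii), and choose $e$ with $W_e=K^m\setminus A$. Suppose that some $f\in A$ satisfies \eqref{final}. Then $f\in X(a,M)\cap R^m\subseteq\Phi(a,M)$. Since $f\notin Z_s$, we get $f\in W_e$, which is a contradiction.

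Now let $f\in K^m\setminus A$. Take $a$ and $M$ from Lemma~\ref{cover}, and take $s$ with $Z_s=\Phi(a,M)\setminus\{f\}$. As $f\in W_e$, we have $(e,a,M,s)\in D$. So \eqref{final} holds, and (iii) follows.
\end{proof}

For $K=\qq(t)$, writing \eqref{final} as a single equation gives the first theorem of the introduction. Passing to complements within $R^m$ gives the following form of the result.

\begin{cor}\label{trace}
Assume \eqref{real}. The intersections of $R^m$ with diophantine subsets of $K^m$ are exactly the listable subsets of $R^m$.
\end{cor}

\section{The quantifier hierarchy}\label{secthier}

We now drop assumption \eqref{real}.

\begin{lem}\label{hierconst}
Let $r\geq1$. Every $\Sigma^0_r$-set $D\subseteq C_0^l$ is definable in $K$ by a $\Sigma_r$-formula.
\end{lem}

\begin{proof}
For $r=1$ this is Proposition~\ref{const}. There is a computable bijection $\nat\to C_0$, so a $\Sigma^0_{r+1}$-set $D\subseteq C_0^l$ can be written as
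\[
D=\{x\in C_0^l\mid\exists y\in C_0:(x,y)\notin D'\}
\]
for some $\Sigma^0_r$-set $D'\subseteq C_0^{l+1}$. As $C_0$ is diophantine, a $\Sigma_r$-formula for $D'$ yields a $\Sigma_{r+1}$-formula for $D$.
\end{proof}

\begin{thm}\label{hier}
Let $r\geq2$. A set $A\subseteq K^m$ is definable by a $\Sigma_r$-formula if and only if it is $\Sigma^0_r$.
\end{thm}

\begin{proof}
Only one implication needs proof. Let $A$ be $\Sigma^0_r$. Then so is
\[
D=\{s\in C_0\mid Z_s=\{g\}\text{ for some }g\in A\},
\]
and by Lemma~\ref{hierconst} this set is defined by a $\Sigma_r$-formula. We have $f\in A$ if and only if $f\in Z_s$ for some $s\in D$. For $s\in C_0$, the condition $f\in Z_s$ is given by a universal formula in $(s,f)$, by Proposition~\ref{finite}. Since $r\geq2$, the conjunction of a $\Sigma_r$-formula and a universal formula is equivalent to a $\Sigma_r$-formula. Quantifying existentially over $s$ preserves this form.
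\end{proof}

In particular, the quantifier hierarchy of $K$ does not collapse at any level.

\section{Finitely generated subrings}\label{sectfingen}

A listable set and its complement are both $\Sigma^0_2$. Finitely generated subrings are listable, so Theorem~\ref{hier} gives the corollary stated in the introduction. Under \eqref{real} we can say more.

\begin{cor}\label{rings}
Assume \eqref{real}, and let $R$ be the integral closure of $\zz[t]$ in $K$. Every finitely generated subring $R'$ of $R$ is universally definable in $K$, with a number of quantifiers independent of $R'$.
\end{cor}

\begin{proof}
The ring $R$ is finitely generated, and membership in a finitely generated subring of a finitely generated commutative ring is decidable by Gr\"obner basis methods over $\zz$; see \cite[Chapter~4]{AL}. Now apply Theorem~\ref{main}.
\end{proof}

\begin{rem}
If \eqref{real} holds and $R$ is diophantine in $K$, then Theorem~\ref{hier} extends to $r=1$. Indeed, given a listable $A\subseteq K^m$, apply Corollary~\ref{trace} to the set of $(f_0,\dots,f_m)\in R^{m+1}$ with $f_0\neq0$ and $(f_1/f_0,\dots,f_m/f_0)\in A$. Our method does not show that $R$ is diophantine, because the sets $X(a,M)$ contain infinitely many elements outside $R^m$.
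\end{rem}

\begin{ques}
Is $\zz[t]$ diophantine in $\qq(t)$?
\end{ques}

\begin{ques}
Does Theorem~\ref{main} have an analogue without orderings? For instance, is every decidable subset of $\zz[\sqrt{-1}][t]$ universally definable in $\qq(\sqrt{-1})(t)$?
\end{ques}

\begin{thebibliography}{99}

\bibitem{AL} W.~Adams and P.~Loustaunau, \emph{An Introduction to Gr\"obner Bases}, Grad. Stud. Math. 3, Amer. Math. Soc., 1994.

\bibitem{ABHS} L.~Alp\"oge, M.~Bhargava, W.~Ho and A.~Shnidman, Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field, arXiv:2501.18774.

\bibitem{BDD} K.~J. Becher, N.~Daans and P.~Dittmann, Uniform existential definitions of valuations in function fields in one variable, preprint, 2023.

\bibitem{BB} M.~Bhargava and A.~Burungale, A Diophantine definition of $\zz$ in $\qq$, arXiv:2611.16130.

\bibitem{CTJ} J.-L. Colliot-Th\'el\`ene and U.~Jannsen, Sommes de carr\'es dans les corps de fonctions, \emph{C. R. Acad. Sci. Paris S\'er. I} 312 (1991), 759--762.

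\bibitem{Daa} N.~Daans, Universally defining finitely generated subrings of global fields, \emph{Doc. Math.} 26 (2021), 1851--1869.

\bibitem{DD} N.~Daans and P.~Dittmann, Universally defining subrings in function fields, arXiv:2404.02749.

\bibitem{Den1} J.~Denef, The Diophantine problem for polynomial rings and fields of rational functions, \emph{Trans. Amer. Math. Soc.} 242 (1978), 391--399.

\bibitem{Den2} J.~Denef, Diophantine sets over $\zz[T]$, \emph{Proc. Amer. Math. Soc.} 69 (1978), 148--150.

\bibitem{DP} P.~Dittmann and F.~Pop, Characterizing finitely generated fields by a single field axiom, \emph{Ann. of Math.} 198 (2023), 1203--1227.

\bibitem{FJ} M.~Fried and M.~Jarden, \emph{Field Arithmetic}, 3rd ed., Springer, 2008.

\bibitem{NF} \emph{Hilbert's tenth problem over number fields}, preprint, arXiv:2612.08971.

\bibitem{IT} L.~Illusie and M.~Temkin, Expos\'e X: Gabber's modification theorem (log smooth case), \emph{Ast\'erisque} 363--364 (2014), 167--212.

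\bibitem{Jan} U.~Jannsen, Hasse principles for higher-dimensional fields, \emph{Ann. of Math.} 183 (2016), 1--71.

\bibitem{KS} M.~Kerz and S.~Saito, Cohomological Hasse principle and motivic cohomology for arithmetic schemes, \emph{Publ. Math. IH\'ES} 115 (2012), 123--183.

\bibitem{KR} K.~H. Kim and F.~W. Roush, Diophantine unsolvability over $p$-adic function fields, \emph{J. Algebra} 176 (1995), 83--110.

\bibitem{Koe} J.~Koenigsmann, Defining $\zz$ in $\qq$, \emph{Ann. of Math.} 183 (2016), 73--93.

\bibitem{KP} P.~Koymans and C.~Pagano, Hilbert's tenth problem via additive combinatorics, arXiv:2412.01768.

\bibitem{LN} S.~Lang and A.~N\'eron, Rational points of abelian varieties over function fields, \emph{Amer. J. Math.} 81 (1959), 95--118.

\bibitem{Mat} Yu.~Matiyasevich, Enumerable sets are Diophantine, \emph{Soviet Math. Dokl.} 11 (1970), 354--357.

\bibitem{OVV} D.~Orlov, A.~Vishik and V.~Voevodsky, An exact sequence for $K^M_*/2$ with applications to quadratic forms, \emph{Ann. of Math.} 165 (2007), 1--13.

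\bibitem{PV} H.~Pasten and X.~Vidaux, Diophantine sets over global function fields, arXiv:2611.31218.

\bibitem{Sil} J.~H. Silverman, \emph{The Arithmetic of Elliptic Curves}, 2nd ed., Springer, 2009.

\end{thebibliography}
\end{document}
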